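\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Every invariant dendritic lamination admits a conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invariant lamination of the circle whose quotient is a dendrite admits a conformal welding. The degree is arbitrary, and nothing is assumed about recurrence or renormalization. Equivalently, the pinched disk model of a polynomial with connected Julia set and only repelling cycles is realized by a conformal map of the basin of infinity, even when the Julia set is not locally connected. For unicritical laminations, this gives a welding for every angle with non-periodic kneading sequence. It also follows that such a Julia set is locally connected whenever it is Sobolev removable.
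\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation \& Background}
A \emph{lamination} is a closed equivalence relation $\approx$ on the unit circle $\T$ whose classes are finite and have pairwise disjoint convex hulls. It is \emph{dendritic} if $\T/{\approx}$ contains no simple closed curve. It is \emph{$d$-invariant} if $z\mapsto z^d$ maps each class onto a class and sends consecutive points of a class to consecutive points. A \emph{conformal welding} of $\approx$ is a conformal map $\varphi$ of $\Ch\setminus\overline\D$ which fixes $\infty$, extends continuously to $\T$, and satisfies
\[
\varphi(x)=\varphi(y)\quad\Longleftrightarrow\quad x\approx y\qquad(x,y\in\T).
\]
Invariant laminations were introduced by W.~Thurston \cite{Th} as models of Julia sets. We ask which of these models can be drawn conformally in the plane. For general gluings a welding need not exist, and a single bad point can be the obstruction \cite{Oi}.

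There have been two approaches. The first is to find a polynomial with the given lamination and to prove that its Julia set is locally connected. This works in the finitely renormalizable case, by theorems of Yoccoz \cite{Hub}, Kahn and Lyubich \cite{KL}, and Kozlovski and van Strien \cite{KvS}. It also works for several infinitely renormalizable classes with a priori bounds; see \cite{Du,KKL}. It cannot work in general. Douady and Hubbard found infinitely renormalizable quadratic Julia sets that are not locally connected \cite{Mi}, and Levin \cite{Le} found examples in which no other parameter has the same combinatorics.

The second approach starts from the lamination. P.~Lin and S.~Rohde \cite{LR} gave a sufficient condition for a H\"older continuous welding. L.~Huang \cite{Hu} verified it for quadratic laminations satisfying a combinatorial Collet--Eckmann condition, and showed that this condition holds for almost every angle. This recovers by welding a theorem of Smirnov \cite{Sm} and of Graczyk and \'Swi\k{a}tek \cite{GS}. The method needs good geometry at a positive proportion of scales, so it does not reach infinitely renormalizable laminations.

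One earlier result suggests that a welding may exist even when the polynomial does not provide it. Petersen's Blaschke model for a quadratic Siegel disk is locally connected for every irrational rotation number \cite{Pe}.

\subsection{Statement of Results}
We show that no condition is needed.

\begin{theorem}\label{main}
Let $d\ge2$. Every $d$-invariant dendritic lamination admits a conformal welding.
\end{theorem}

Let $\approx_\alpha^{(d)}$ be the unicritical lamination defined by the itineraries with respect to the $d$-th roots of $\alpha\in\T$, as in \cite{Hu}. If the kneading sequence of $\alpha$ is not periodic, this lamination is invariant and dendritic \cite{BK,Ki2}. We therefore have the following.

\begin{corollary}
For every $d\ge2$ and every $\alpha\in\T$ with non-periodic kneading sequence, $\approx_\alpha^{(d)}$ admits a conformal welding.
\end{corollary}

The theorem has a counterpart in the dynamical plane. The fibers in the next statement are recalled in Section~\ref{fibers}. They are all points exactly when the Julia set is locally connected. A compact set $K$ is \emph{Sobolev removable} if every continuous function on $\C$ with finite Dirichlet energy off $K$ lies in $W^{1,2}_{\rm loc}(\C)$.

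\begin{theorem}\label{poly}
Let $f$ be a polynomial whose Julia set $J_f$ is connected and whose cycles in $\C$ are all repelling.
\begin{enumerate}
\item There is a continuous map of $\Ch$ onto itself which is conformal off $J_f$ and identifies two distinct points exactly when they lie in the same fiber.
\item If $J_f$ is Sobolev removable, then it is locally connected.
\item If the welding of the lamination of $f$ is unique up to affine maps, then it is the Riemann map of a locally connected polynomial Julia set with this lamination.
\end{enumerate}
\end{theorem}

In Levin's examples no polynomial can provide the welding, so there it exists and is not unique. We do not obtain a modulus of continuity, and we do not treat laminations with infinite gaps.

The proof builds on two developments of 2026. One is OpenAI's solution of Koebe's circle domain conjecture \cite{O1}, on which our results depend through Theorem~\ref{koebe}. The way we use it in Section~\ref{cover} is adapted from the companion paper \cite{O2}. The other is Z.~Ye's proof of Sullivan's theorem by hyperbolic area \cite{Ye}; see also \cite{PRW}. The idea of applying Koebe's theorem to welding comes from C.~Bishop \cite{Bi}. The new steps are a separation theorem for invariant laminations (Section~\ref{sep}) and a theorem excluding wandering disks for maps that are not holomorphic on those disks (Section~\ref{area}). We use no puzzle estimates and no a priori bounds.

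Section~\ref{pre} contains the preliminaries and an overview. Sections~\ref{sep}--\ref{cover} develop the tools, and Section~\ref{proofs} proves the theorems.

\section{Preliminaries}\label{pre}
We write $D_r=\{|z|<r\}$. A family of sets is a \emph{null family} if, for each $\delta>0$, only finitely many members have diameter greater than $\delta$. A quasiconformal map of $\C$ is \emph{principal} if it is conformal near $\infty$ and equals $\zeta+O(1/\zeta)$ there.

\subsection{Laminations and Fibers}\label{fibers}
Call a monic polynomial \emph{dendritic} if its Julia set is connected and all its cycles in $\C$ are repelling.

\begin{theorem}[Kiwi \cite{Ki1}]\label{kiwi}
The Julia set of a dendritic polynomial $f$ of degree $d$ has an upper semicontinuous partition into non-separating continua, called \emph{fibers}, with the following properties.
\begin{enumerate}
\item $f$ maps fibers onto fibers, and every preperiodic point is a fiber.
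\item Any two distinct fibers are separated in $J_f$ by a preperiodic point.
\item The impression of each external angle lies in one fiber. Identifying the angles that belong to the same fiber gives a $d$-invariant dendritic lamination.
\end{enumerate}
Every $d$-invariant dendritic lamination arises in this way.
\end{theorem}

Here periodic points count as preperiodic. Properties (1) and (2) give an intrinsic description of the fibers:
\begin{equation}\label{intrinsic}
\parbox{0.8\textwidth}{a nondegenerate continuum in $J_f$ lies in a fiber if and only if it contains no preperiodic point.}
\end{equation}

From now on we fix $f$, with lamination $\approx$ and basin of infinity $\Omega\ni\infty$. Let $\pi:\Ch\to X$ collapse each fiber to a point. By Moore's theorem, $X$ is a sphere. We regard $\Omega$ as a dense open subset of $X$. Its complement is the dendrite $J=\pi(J_f)$. The B\"ottcher coordinate identifies $X$ with $(\Ch\setminus\D)/{\approx}$. So Theorem~\ref{main} asks for a homeomorphism $X\to\Ch$ which is conformal on $\Omega$.

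The polynomial induces a branched covering $g:X\to X$ of degree $d$. Let $\PP\subset J$ be the countable set of its preperiodic points. Since classes are finite, these are exactly the images of the preperiodic points of $f$ in $J_f$. Every arc in $J$ contains infinitely many of them.

\subsection{Tests and Flattening}
We follow the terminology of \cite{O1}.

\begin{definition}[Tests]
A \emph{test} is a continuous function $u:X\to\R$ which lies in $W^{1,2}_{\rm loc}(\Omega)$ and has finite energy $\E(u)=\int_\Omega|\nabla u|^2$. A finite list of tests is a \emph{null list} if, for any two distinct members $u,u'$, the set $(u,u')(J)\subset\R^2$ has zero area.
\end{definition}

A Lipschitz function of finitely many tests is a test. If $u$ is a test, so is $u\circ g$, and $\E(u\circ g)=d\,\E(u)$.

For an open set $I\subset\R$ of finite measure, put $\sigma_I(t)=\int_0^t\mathbf 1_{\R\setminus I}$. We call $\sigma_I\circ u$ a \emph{flattening} of $u$ of size $|I|$. Flattening does not increase $|\nabla u|$, changes values by at most $|I|$, keeps the value $0$, and preserves null lists. The function $\sigma_I\circ u$ is locally constant on $u^{-1}(I)$. Hence a flattening of arbitrarily small size makes a test locally constant on an open set containing any given countable set. Note that a function which is locally constant on an open subset of $X$ takes only countably many values there.

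\subsection{Models}
\begin{definition}[Models]
A \emph{model} is a continuous surjection $\Pi:\Ch\to X$ with connected point preimages, which over $\Omega$ is the inverse of a conformal map
\[
h(z)=z+b(\Pi)/z+O(z^{-2}).
\]
We put $F=\Pi^{-1}(J)$ and call $\Pi^{-1}(x)$ the \emph{fiber of $\Pi$} over $x$. The model \emph{retains} a test $u$ if $u\circ\Pi\in W^{1,2}(\Ch)$ and its gradient vanishes almost everywhere on $F$.
\end{definition}

The preimage of a connected set under a model is connected. If $\Pi$ retains $u$, the total energy of $u\circ\Pi$ is $\E(u)$. If $\psi$ is a principal quasiconformal map which is conformal off $F$, then $\Pi\circ\psi^{-1}$ is a model that retains the same tests.

The maps $h$ form a normal family. The numbers $b(\Pi)$ and the sets $F$ are uniformly bounded, and $h(z)-z=O(1/z)$ uniformly. We fix a large $R$, depending only on $f$, with $f^{-1}(D_R)\subset D_R$. A planar continuum of small capacity has small diameter. So there is a function $\omega$ with $\omega(0+)=0$ and the following property. If $\Pi$ retains a test $u$ which vanishes for $|z|\ge R$, and $u\ge1/2$ on a connected set $A\subset X$, then
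\begin{equation}\label{diam}
\diam\Pi^{-1}(A)\le\omega(\E(u)).
\end{equation}

Models can be pulled back as in Thurston's iteration.

\begin{lemma}\label{pullback}
For every model $\Pi$ there are a model $\Pi'$ and a polynomial $Q$ of degree $d$ with $\Pi\circ Q=g\circ\Pi'$. The critical values of $Q$ lie over those of $g$. The fibers of $\Pi'$ are the components of the $Q$-preimages of the fibers of $\Pi$. If $\Pi$ retains $u$, then $\Pi'$ retains $u\circ g$.
\end{lemma}

\begin{proof}
Let $V$ be the set of critical values of $g$, and choose one point in each fiber of $\Pi$ over $V$. These fibers are non-separating continua. Thus $\Pi$ and the inclusion identify the fundamental groups of $X\setminus V$, of $\Pi^{-1}(X\setminus V)$, and of the complement of the chosen points. The monodromy of $g$ then defines a covering $Q$ of $\Ch$ by a sphere, branched over the chosen points. The map $\Pi\circ Q$ lifts through $g$ to a map $\Pi'$ with the stated fibers. Give the covering sphere the complex structure that makes $Q$ holomorphic, and the coordinate that normalizes $\Pi'$. The last assertion follows from $(u\circ g)\circ\Pi'=(u\circ\Pi)\circ Q$.
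\end{proof}

A \emph{circle domain} is a domain whose complementary components are points and round disks. We need Koebe's conjecture in the following form.

\begin{theorem}[OpenAI \cite{O1,O2}]\label{koebe}
Let $G\subset\Ch$ be a domain containing $\infty$. Let $X_G$ be the sphere obtained by collapsing each complementary component of $G$, and let $B=X_G\setminus G$. Let $u_1,\dots,u_m$ be continuous real functions on $X_G$ with finite energy on $G$. Suppose that $(u_i,u_j)(B)$ has zero area for $i\ne j$.

Then there is a conformal map $h(z)=z+O(1/z)$ of $G$ onto a circle domain with the following property. If $\pi_h:\Ch\to X_G$ is the continuous extension of $h^{-1}$, then each $u_i\circ\pi_h$ lies in $W^{1,2}(\Ch)$, and its gradient vanishes almost everywhere off $h(G)$.
\end{theorem}

\begin{remark}
This statement combines two parts of the cited work. For arbitrary $G$, and functions smooth on $G$, the corollary on scalar retained tests in \cite{O1} gives $h$ as a limit of maps to finitely connected circle domains. These domains carry functions that agree with the $u_i$ on cores exhausting $G$. Their remaining energy tends to zero, and so does the sum of their squared oscillations on the complementary disks.

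Section~3 of \cite{O2} fills the disks with constants, takes a weak limit, identifies it with $u_i\circ\pi_h$, and removes the smoothness assumption. That section is written for a totally disconnected complement. It uses this only to cover $B$ by arbitrarily small disks of $X_G$ bounded by curves in $G$. Such covers exist for every $G$ \cite[Section~2]{O1}, so the argument applies unchanged.
\end{remark}

\subsection{Structure of proofs}
By \eqref{diam}, we want models which retain tests of small energy peaking at every point of $J$. We obtain them in four steps.
\begin{enumerate}
\item Tests separate the points of $X$. Hence there are peaks of small energy at the preperiodic points (Section~\ref{sep}).
\item Removing tiny neighborhoods of these points from $J$ leaves a totally disconnected set, and Theorem~\ref{koebe} applies. In the resulting model, a point outside these neighborhoods can only be blown up to a round disk (Section~\ref{open}).
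\item If the point has an infinite orbit, its disk behaves like a wandering domain. A hyperbolic area argument along Thurston's iteration shows that it is no obstruction (Section~\ref{area}).
\item The peaks at all points can be arranged in a null list, so that one model retains them all (Section~\ref{cover}).
\end{enumerate}

\section{Tests Separate Points}\label{sep}

\subsection{One Nonconstant Test}
A test can be built from a measure of finite logarithmic energy on the leaves, as with the gluing measures of \cite{LR}. Such a measure need not exist. In that case we use the flexibility of log-singular gluings, in the spirit of \cite{Bi}.

\begin{lemma}\label{one}
There is a test which is harmonic on $\Omega$ and nonconstant on $J$.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset C(\T)$ consist of the functions that are constant on classes. Suppose that $\mathcal C\cap H^{1/2}$ contains only constants. Let $\gamma:\T\to J$ be the quotient map.

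Let $m$ be a real measure of norm $1$ which annihilates $\mathcal C$, so that $\gamma_*m=0$. Let $Z$ be the set where the logarithmic potential of $|m|$ is infinite. It has capacity zero. Put $m_s=m|_Z$ and $m_a=m-m_s$. We claim that $\|m_s\|\ge1/2$. If $\gamma_*m_a^+$ and $\gamma_*m_a^-$ are mutually singular, this follows from
\[
\|m_a\|=\|\gamma_*m_a\|=\|\gamma_*m_s\|\le\|m_s\|.
\]
Otherwise, restrict $m_a^\pm$ to a set where the potential is bounded, and multiply them by suitable bounded densities. This gives nonzero, mutually singular, positive measures $m_1,m_2$ of finite energy with $\gamma_*m_1=\gamma_*m_2$. The primitive of $m_1-m_2$ is continuous, nonconstant and in $H^{1/2}$. If $\theta\approx\theta'$, an arc between them is a union of classes up to a finite set, so it has the same mass for $m_1$ and $m_2$. Thus the primitive lies in $\mathcal C$, a contradiction. The claim follows.

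Now let $u\in C(\T)$ satisfy $\dist(u,\mathcal C)\le1$, and let $\varepsilon>0$. Let $\mathcal V$ be the convex set of continuous $v$ with $\|v\|_\infty\le2$ and $H^{1/2}$ seminorm less than $\varepsilon$. We show that $\dist(u-v,\mathcal C)\le1/2$ for some $v\in\mathcal V$. If not, the Hahn--Banach theorem gives a measure $m$ as above with $\int(u-v)\,dm\ge1/2$ for all $v\in\mathcal V$. A compact set of capacity zero has cutoff functions with arbitrarily small support and seminorm. Applying this to compact subsets of $Z$ that carry most of $m_s^+$ and of $m_s^-$, we get
\[
\sup_{v\in\mathcal V}\int v\,dm\ge2\|m_s\|\ge1\ge\int u\,dm,
\]
which is a contradiction.

Start from $u=\operatorname{Re}z$ and iterate this step, with rescaling and with summable choices of $\varepsilon$. The corrections converge uniformly and in $H^{1/2}$. We obtain an element of $\mathcal C\cap H^{1/2}$ which is as close to $u$ in seminorm as we like, and hence nonconstant. So our assumption was false. The harmonic extension of a nonconstant element of $\mathcal C\cap H^{1/2}$ is the required test.
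\end{proof}

\subsection{Separation}
\begin{proposition}\label{separate}
For every $x\in X$ and every neighborhood $U$ of $x$, there is a test with values in $[0,1]$ which is supported in $U$ and equals $1$ near $x$.
\end{proposition}

\begin{proof}
Write $x\equiv y$ if all tests agree at $x$ and $y$. We call the equivalence classes \emph{blocks}. This is a closed relation, and each point of $\Omega$ is a block. By compactness, every neighborhood of a block supports a test with values in $[0,1]$ which equals $1$ near the block. So it suffices to show that all blocks are points.

\emph{Blocks are connected.} Let $x\equiv y$, and suppose that some point $c$ of the arc $[x,y]\subset J$ is not in their block. Take a test $u$ which vanishes at $x$ and $y$ and equals $1$ on an open neighborhood $N$ of $c$. The set $J\setminus N$ splits into two disjoint compact sets, one containing $x$ and one containing $y$. Let $\chi$ be continuous on $X$, smooth on $\Omega$, and equal to $0$ near the first set and to $1$ near the second. Then $(1-u)\chi$ is a test separating $x$ from $y$, a contradiction.

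\emph{Components of the preimage of a block are blocks.} The map $g$ sends blocks into blocks, because $u\circ g$ is a test whenever $u$ is. Conversely, let $T$ be a block and $u$ a test. For each $k$, the function $y\mapsto\sum_{g(x)=y}u(x)^k$, summed with multiplicity, is a test. Hence it is constant on $T$. It follows that $u$ takes finitely many values on $g^{-1}(T)$, so it is constant on each component.

Suppose that some block is not a point. It then contains a point of $\PP$. So there is a nondegenerate block $T$ which is a component of $g^{-p}(T)$ for some $p\ge1$. Put $Y=\pi^{-1}(T)$.

By \cite[Theorem~B]{BOPT}, a non-separating invariant continuum which is a component of its own preimage, and contains no attracting or parabolic point, is the filled Julia set of a polynomial-like restriction. We apply this to $f^p$ and $Y$. The degree $\delta$ of the restriction is at least $2$, since $Y$ is not a point. The straightening theorem \cite{DH} gives a conjugacy $\psi$ from $f^p$ near $Y$ to a dendritic polynomial $f_1$. By \eqref{intrinsic}, $\psi$ maps the fibers in $Y$ onto the fibers of $f_1$. Let $u$ be the test given by Lemma~\ref{one} for $f_1$. The function $u\circ\psi$ need not be constant on the fibers outside $Y$, and we now correct this.

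Let $\zeta$ be $\psi$ followed by the B\"ottcher coordinate of $f_1$. On an annulus $A=\{1<|\zeta|<r\}$ around $Y$, the map $f^p$ becomes $\zeta^\delta$. Choose $r_0>1$ so small that every block meeting $A_0=\{r_0\le|\zeta|\le r_0^\delta\}$ lies in $A$. Such a block is a non-separating continuum, so it has a Jordan neighborhood compactly contained in $A$. Hence there are finitely many tests $\chi_i\ge0$, each supported in such a Jordan domain, with $\sum\chi_i\ge1$ on $A_0$.

Pull the $\chi_i$ back by all branches of $\zeta^{1/\delta^n}$, $n\ge0$, and extend by zero. We obtain a family of tests $\chi_q$ with uniformly bounded values and energies. Their sum is at least $1$ on $\{1<|\zeta|\le r_0^\delta\}$. In the hyperbolic metric of $\{|\zeta|>1\}$, their supports have bounded diameter, and each unit ball meets a bounded number of them. Choose a point $\zeta_q$ in each support and set
\[
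\hat u=\frac{\sum_qu(\zeta_q)\chi_q}{\sum_q\chi_q}\quad\text{on }\{1<|\zeta|<r_0^\delta\},\qquad \hat u=u\circ\psi\quad\text{on }Y.
\]
The function $\hat u$ is constant on fibers. It is continuous, because the oscillation of $u$ on hyperbolic balls of fixed radius tends to zero at the circle. We have $\nabla\hat u=\sum(u(\zeta_q)-\hat u)\nabla\chi_q/\sum\chi_q$ on $\Omega$. So for some constants $C,C'$, the energy of $\hat u$ on $\Omega$ is at most
\[
C\sum_q\Big(\osc_{B(\zeta_q,C)}u\Big)^2\le C'\int_{|\zeta|>1}|\nabla u|^2<\infty,
\]
where the inequality holds because $u$ is harmonic. Multiply $\hat u$ by a test which equals $1$ near $T$ and has small support. The result is a test that is not constant on $T$, a contradiction.
\end{proof}

\subsection{Negligible Points}
For a bounded function $u$ on $\Omega$ and $x\in J$, let $\osc(u,x)$ be the difference between its upper and lower limits at $x$.

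\begin{definition}[Almost tests and negligible points]
An \emph{almost test} is a bounded continuous function $u$ on $\Omega$ of finite energy such that, for each $\delta>0$, only finitely many $x\in J$ have $\osc(u,x)\ge\delta$.

A point $x\in J$ is \emph{negligible} if there are almost tests $u_n$ with values in $[0,1]$, each equal to $1$ near $x$, such that $\sup\E(u_n)<\infty$ and $u_n\to0$ pointwise on $\Omega$.
\end{definition}

An almost test whose oscillation is zero everywhere extends to a test. If $g(x)$ is negligible, then so is $x$, as the functions $u_n\circ g$ show.

\begin{lemma}\label{peak}
Let $x$ be negligible, $U$ a neighborhood of $x$, and $\varepsilon>0$. There is an almost test $w$ with values in $[0,1]$, supported in $U$ and equal to $1$ near $x$, such that $\E(w)<\varepsilon$ and $\osc(w,\cdot)\le1/8$.

Every $x\in\PP$ is negligible, and for these points $w$ can be chosen to be a test.
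\end{lemma}

\begin{proof}
The gradients of the $u_n$ tend weakly to zero. By Mazur's lemma we may pass to convex combinations and assume that $\E(u_n)\to0$. Let $\chi$ be given by Proposition~\ref{separate}. Then $\E(\chi u_n)\to0$ by dominated convergence. Construct eight such functions, each supported in the open set where the previous one equals $1$. Their average is the required $w$. It is a test if the $u_n$ are tests.

Let $x\in\PP$ have period $p$. The point $\pi^{-1}(x)$ is repelling. Take a test $\chi$ as in Proposition~\ref{separate}, supported in a small linearizing disk. Pull it back by the branch of $f^{-pn}$ that fixes this point, and extend by zero. This gives tests $u_n$ of the same energy whose supports shrink to $x$. For strictly preperiodic points, compose with an iterate of $g$.
\end{proof}

\section{Opening the Julia Set}\label{open}
Theorem~\ref{koebe} requires a domain, so we add to $\Omega$ tiny neighborhoods of the points of $\PP$. One extra test keeps these neighborhoods tiny in every model we use.

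\begin{proposition}\label{opening}
Let $\U$ be a null list whose members are locally constant on an open set $O\supset\PP$. Let $Z\subset J\setminus\PP$ be finite, $M\ge0$ and $\eta>0$. There are an open set $S$ with $\PP\subset S\subset O\setminus Z$ and a test $w$ with the following properties.
\begin{enumerate}
\item Some model retains $\U\cup\{w\}$ and has only points and round disks as fibers over $J\setminus S$.
\item If $0\le m\le M$ and a model $\Pi$ retains $w\circ g^m$, then the diameters of the components of $\Pi^{-1}(g^{-m}S)$ add up to at most $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enumerate $\PP$, and let $\eta_j$ be a decreasing positive sequence, to be fixed below. We choose inductively open disks $S_j\subset U_j$ in $X$ and tests $w_j$. We arrange that $\partial S_j$ misses $\PP$ and that $w_j$ is locally constant near each point of $\PP$.

Let $p_j$ be the first point of $\PP$ outside $S_1\cup\dots\cup S_{j-1}$. Choose a disk $U_j\ni p_j$ in $O\setminus Z$ which misses $\{|z|\ge R\}$ and the closures of the earlier $S_i$, and on which the earlier $w_i$ are constant. Lemma~\ref{peak}, followed by a flattening and a rescaling, gives a test $w_j$ with values in $[0,1]$ which is supported in $U_j$, equals $1$ near $p_j$, is locally constant near $\PP$, and has $\E(w_j)<\eta_j$. Let $S_j\ni p_j$ be a small disk on which $w_j=1$ and whose boundary misses $\PP$. Put
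\[
S=\bigcup_jS_j,\qquad w=\sum_j5^{-j}w_j.
\]

The test $w$ is locally constant on $S$ and vanishes off $O$. Since the members of $\U$ take countably many values on $O$, the list $\U\cup\{w\}$ is null. The set $J\setminus S$ contains no point of $\PP$, so it is totally disconnected. Therefore $G=\Omega\cup\pi^{-1}(S)$ is a domain whose complementary components are the fibers of $f$ over $J\setminus S$. Our tests are locally constant on $\pi^{-1}(S)$, so they have finite energy on $G$. Apply Theorem~\ref{koebe}, and compose $\pi_h$ with the natural map $X_G\to X$. This proves (1).

On $U_j$, the function $5^jw$ differs by a constant from $w_j+r_j$, where $r_j=\sum_{i>j}5^{j-i}w_i$. Here $0\le r_j\le1/4$ and $\E(r_j)\le\eta_j/16$. Define
\[
\tilde w_j=\min\{1,\ 2(w_j+r_j-1/4)_+\}\quad\text{on }U_j,
\]
and extend it by zero. It is supported in the support of $w_j$, equals $1$ on $S_j$, and has energy at most $7\eta_j$. Locally it is a Lipschitz function of $w$. So a model that retains $w\circ g^m$ also retains $\tilde w_j\circ g^m$. The set $g^{-m}(S_j)$ has at most $d^M$ components. By \eqref{diam}, the sum in (2) is at most $\sum_jd^M\omega(7d^M\eta_j)$, and we choose the $\eta_j$ to make this at most $\eta$.
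\end{proof}

\section{No Wandering Disks}\label{area}
This section proves the main dynamical statement.

\begin{proposition}\label{negligible}
Every point of $J$ is negligible.
\end{proposition}

By Lemma~\ref{peak} we may assume that $x\notin\PP$. After replacing $x$ by a forward image, we may assume that none of the distinct points $x_j=g^j(x)$, $j\ge0$, is a critical value of $g$. Fix a finite point $z_0\in\Omega$ and put
\[
P_k=\{\infty\}\cup\bigcup_{i=0}^kf^{-i}(z_0).
\]
Note that $f(P_k)\subset P_k\cup\{f(z_0)\}$. All hyperbolic metrics have curvature $-1$.

\subsection{A Model with a Disk of Bounded Area}
Ye's argument \cite{Ye} bounds the hyperbolic area of a wandering set for a single holomorphic map. No such map is available here, so we average along a sequence of pullbacks. We must also keep the fiber round, since a thin fiber would have small area for no useful reason.

\begin{lemma}\label{bounded}
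For each $k\ge1$ there are a model $\Pi$ and an open set $S'\subset X$ such that:
\begin{enumerate}
\item the diameters of the components of $\Pi^{-1}(S')$ add up to at most $1/k$, and the fibers over $J\setminus S'$ form a null family;
\item the fiber $\Pi^{-1}(x)$ is a point or a round disk, and its area in the hyperbolic metric of $\Ch\setminus h(P_k)$ is at most $2\pi(d+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\#P_k$. Apply Proposition~\ref{opening} with the empty list, $Z=\{x_1,\dots,x_M\}$ and $\eta=1/k$, and let $\Pi_0$ be the model it gives. Lemma~\ref{pullback} yields models $\Pi_1,\dots,\Pi_M$ and polynomials $Q_m$ with $\Pi_m\circ Q_m=g\circ\Pi_{m+1}$. Each $\Pi_m$ satisfies (1) with $S'=g^{-m}S$. So does each deformation of $\Pi_m$ by a principal quasiconformal map that is conformal off $\Pi_m^{-1}(J)$.

For $1\le m\le M$ put
\[
\Delta_m=\Pi_0^{-1}(x_m),\qquad E_m=\Pi_m^{-1}(x),\qquad R_m=Q_0\circ\dots\circ Q_{m-1}.
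\]
The polynomial $R_m$ is univalent near $E_m$ and maps it onto $\Delta_m$. If some $\Delta_m$ is a point, then $\Pi_m$ is the required model. So assume that all the $\Delta_m$ are round disks.

\emph{Step 1: making all the $E_m$ round.} For a Beltrami coefficient $\mu$ supported on $\Delta_1\cup\dots\cup\Delta_M$, let $\psi_m$ be the principal solution for $R_m^*\mu$, where $R_0$ is the identity. We claim that $\mu$ can be chosen so that $\psi_m(E_m)$ is a round disk for all $1\le m\le M$.

Let $\theta_m:\overline\D\to E_m$ be the conformal map for which $R_m\circ\theta_m$ is a fixed affine map onto $\Delta_m$. Given $\mu$, let $\chi_m$ be the principal solution for the coefficient equal to $R_m^*\mu$ off $E_m$ and to zero on $E_m$. This coefficient is supported on finitely many other fibers. Hence $\chi_m\circ\theta_m$ is univalent on a disk of radius greater than $1$ which does not depend on $\mu$. Let $e_m$ map the exterior of $\chi_m(E_m)$ conformally onto the exterior of $\D$, with positive derivative at $\infty$. The circle homeomorphism
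\[
\tau_m=e_m\circ\chi_m\circ\theta_m
\]
is quasisymmetric, with a constant independent of $\mu$. Let $\hat\tau_m$ be its Douady--Earle extension \cite{DE}. Define $\Phi(\mu)$ on $\Delta_m$ to be the Beltrami coefficient of $\hat\tau_m\circ(R_m\circ\theta_m)^{-1}$. Then $\|\Phi(\mu)\|_\infty\le\kappa$ for some $\kappa<1$ independent of $\mu$.

Consider $\Phi$ on the closed convex set $\{\|\mu\|_\infty\le\kappa\}\subset L^2$. The maps $\tau_m$ depend continuously on $\mu$ and range in a compact set of homeomorphisms. Uniform convergence of circle homeomorphisms implies pointwise convergence of the Beltrami coefficients of their Douady--Earle extensions. So $\Phi$ is continuous and has relatively compact image. By Schauder's theorem it has a fixed point $\mu$.

For this $\mu$, the map equal to $e_m\circ\chi_m$ off $E_m$ and to $\hat\tau_m\circ\theta_m^{-1}$ on $E_m$ is quasiconformal with coefficient $R_m^*\mu$. It fixes $\infty$ and sends $E_m$ to $\overline\D$. It differs from $\psi_m$ by an affine map, which proves the claim.

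Replace $\Pi_m$ by $\Pi_m\circ\psi_m^{-1}$ and $Q_m$ by $\psi_m\circ Q_m\circ\psi_{m+1}^{-1}$. The new $Q_m$ are again polynomials. Now the fiber of $\Pi_m$ over $x$ is round for $1\le m\le M$.

\emph{Step 2: the area inequality.} Let $h_m$ be the conformal map of $\Pi_m$, and let $\rho_m$ be the hyperbolic density of $\Ch\setminus h_m(P_k)$. Let $\rho_m'\ge\rho_m$ be the density obtained by also removing $h_m(f(z_0))$ and the critical values of $Q_m$. These are at most $d$ further punctures. Define
\[
a_m(j)=\int_{\Pi_m^{-1}(x_j)}\rho_m^2,\qquad
\epsilon_m(j)=\int_{\Pi_m^{-1}(x_j)}\big((\rho'_m)^2-\rho_m^2\big).
\]
The fibers over the $x_j$ are disjoint. So the Gauss--Bonnet formula gives
\[
\sum_ja_0(j)\le2\pi M,\qquad\sum_j\epsilon_m(j)\le2\pi d.
\]
The pullback $Q_m^*\rho'_m$ is the hyperbolic density of a subdomain of $\Ch\setminus h_{m+1}(P_k)$, so it is at least $\rho_{m+1}$. Moreover, $Q_m$ maps the fiber over $x_j$ injectively onto the fiber over $x_{j+1}$. Therefore
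\[
a_{m+1}(j)\le a_m(j+1)+\epsilon_m(j+1),
\]
and by induction
\[
a_m(0)\le a_0(m)+\sum_{i=0}^{m-1}\epsilon_i(m-i).
\]
Sum this over $1\le m\le M$. Each term $\epsilon_i(j)$ occurs at most once, so
\[
\sum_{m=1}^Ma_m(0)\le2\pi M+2\pi dM.
\]
Hence $a_m(0)\le2\pi(d+1)$ for some $m$, and $\Pi_m$ is the required model.
\end{proof}

\subsection{Proof of Proposition~\ref{negligible}}
For each $k$, take the model of Lemma~\ref{bounded}. Let $h_k$ be its conformal map, $\Delta^k$ its fiber over $x$, and $\rho_k$ the hyperbolic density of $\Ch\setminus h_k(P_k)$. Along a subsequence, $h_k$ converges to a conformal map $h$ on $\Omega$, and $\Delta^k$ converges to a point or a closed disk $\Delta$. The set $\Delta$ is disjoint from $h(\Omega)$.

We claim that if $\Delta$ is not a point, then it also misses $\partial h(\Omega)$. Suppose that $\zeta_0\in\Delta\cap\partial h(\Omega)$. Near $J$, every point of $\Omega$ lies within bounded hyperbolic distance of $\bigcup_kP_k$. By the Koebe distortion theorem, every point of $\partial h(\Omega)$ is thus a limit of points of $h_k(P_k)$.

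Since $\partial h(\Omega)$ is a nondegenerate continuum, for each $\zeta\ne\zeta_0$ near $\zeta_0$ it contains a point $\zeta_1$ with $|\zeta_1-\zeta_0|=|\zeta-\zeta_0|$. Comparison with the hyperbolic metric of $\C\setminus\{\zeta_0,\zeta_1\}$ gives
\[
\liminf_k\rho_k(\zeta)\ge c/|\zeta-\zeta_0|,
\]
with an absolute constant $c>0$. The square of the right side is not integrable over $\Delta$. By Fatou's lemma, this contradicts the area bound and proves the claim.

In either case there are Lipschitz functions $\beta_n:\Ch\to[0,1]$ of bounded energy, each equal to $1$ near $\Delta$, which tend to zero locally uniformly on $h(\Omega)$. If $\Delta$ is a point, take shrinking cutoffs. Otherwise take one cutoff supported off $\overline{h(\Omega)}$.

For each $n$, choose $k\ge n$ in our subsequence so large that $\beta_n=1$ near $\Delta^k$ and $\operatorname{Lip}(\beta_n)/k<1/2$. By Lemma~\ref{bounded}(1), the values of $\beta_n$ on $\Pi^{-1}(S')$ lie in an open set $I$ with $|I|\le1/2$. Put
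\[
u_n=\frac{\sigma_I\circ\beta_n\circ h_k}{\sigma_I(1)}.
\]
The oscillation of $u_n$ at $y\in J$ is at most twice that of $\sigma_I\circ\beta_n$ on the fiber over $y$. This is zero for $y\in S'$, and the other fibers form a null family. So $u_n$ is an almost test. It equals $1$ near $x$, has bounded energy, and satisfies $0\le u_n\le2\beta_n\circ h_k$. Hence $u_n\to0$ on $\Omega$, and $x$ is negligible. \qed

\section{Covering the Julia Set by Peaks}\label{cover}

\subsection{Repairing Almost Tests}
\begin{lemma}\label{repair}
Let $u$ be an almost test, let $O\subset X$ be an open set containing all points where its oscillation is positive, and let $\varepsilon>0$. There is a test $u'$ with $u'=u$ on $X\setminus O$ and $\E(u'-u)<\varepsilon$. Its values lie between $\inf u$ and $\sup u$.
\end{lemma}

\begin{proof}
Suppose that $\osc(u,\cdot)\le a$. Let $y_1,\dots,y_N$ be the points with oscillation greater than $a/4$. Choose small disjoint neighborhoods $U_i\subset O$ of them, on each of which $u$ varies by at most $2a$. Let $c_i$ be a value of $u$ on $U_i$. Each $y_i$ is negligible by Proposition~\ref{negligible}, so Lemma~\ref{peak} gives a function $w_i$ for $y_i$ and $U_i$. Put
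\[
u_1=u+\sum_iw_i\,(c_i-u).
\]
This is an almost test with $\|u_1-u\|_\infty\le2a$. It is constant near each $y_i$. At any other point its oscillation is at most $a/4+2a/8=a/2$. The points of positive oscillation still lie in $O$. The energy $\E(u_1-u)$ is as small as we wish if the $U_i$ and the $\E(w_i)$ are small.

Iterate this step with summable errors. The resulting sequence converges uniformly and in energy to the required test.
\end{proof}

\subsection{Null Pairs}
We write $\zeta=s+it$ for the coordinate in the plane of a model.

\begin{lemma}\label{nullpair}
Let $F\subset\C$ be compact. Let $U,v\in W^{1,2}_{\rm loc}(\C)$ be continuous, with $\nabla U=0$ almost everywhere on $F$.
\begin{enumerate}
\item The set $(s,U)(F)$ has zero area.
\item If every set $\{v=\tau\}\cup\{\infty\}$ is connected, then $(v,U)(F)$ has zero area.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the case $v=s$ of part (2). Multiplying $U$ by a cutoff, we may assume that it is supported in a disk $D_L\supset F$. Choose smooth functions $U_k$ supported in $D_L$, converging uniformly to $U$, with $\sum\|\nabla U_k-\nabla U\|_2<\infty$.

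Let $\Gamma_\tau=(\{v=\tau\}\cap D_L)\cup\partial D_L$, which is a continuum. By the coarea formula for Sobolev functions \cite{MSZ}, the following hold for almost every $\tau$. The set $\Gamma_\tau$ has finite length, $\int_{\Gamma_\tau}|\nabla U_k-\nabla U|\to0$, and $\nabla U=0$ at almost every point of $\Gamma_\tau\cap F$ with respect to length.

A continuum of finite length is the image of a Lipschitz path that covers almost every point at most twice. Along this path $U$ is absolutely continuous, and its derivative vanishes almost everywhere over $F$. So $U(\Gamma_\tau\cap F)$ has measure zero, and Fubini's theorem finishes the proof.
\end{proof}

\subsection{A Null List of Peaks}
The next argument follows the plan of \cite[Sections~4 and~5]{O2}. We choose a model which is almost a horizontal slit map, so that only one coordinate has to be repaired.

\begin{proposition}\label{peaks}
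Let $\U$ be a null list and $\varepsilon>0$. After flattenings of arbitrarily small size, $\U$ can be extended to a null list by finitely many tests with the following properties. They take values in $[0,1]$, vanish for $|z|\ge R$, and have energy less than $\varepsilon$. Every point of $J$ has a neighborhood on which one of them equals $1$.
\end{proposition}

\begin{proof}
Let $\|\cdot\|$ be the maximum norm on $\R^2$. Fix a $C^1$ function $\beta:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with
\[
\int_\C\beta'(\|\zeta\|)^2\,dA<\varepsilon/4.
\]
Let $\eta>0$ be small, depending on $\beta$ and $\varepsilon$. Flatten $\U$ so that it is locally constant near $\PP$, and apply Proposition~\ref{opening} with $M=0$ and this $\eta$.

Let $\mathcal M$ be the set of models which retain $\U\cup\{w\}$ and whose nondegenerate fibers over $J\setminus S$ form a null family of closed Jordan disks. It is not empty. Choose $\Pi\in\mathcal M$ with $\operatorname{Re}b(\Pi)>\sup_{\mathcal M}\operatorname{Re}b-\eta$.

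\emph{Step 1: the vertical coordinate.} Let $k=n$ on $F$ and $k=1$ elsewhere. Let $\psi_n=a_n+iv_n=\zeta+c_n/\zeta+\cdots$ be the principal quasiconformal solution of
\[
\partial_sa_n=k\,\partial_t v_n,\qquad\partial_ta_n=-k\,\partial_sv_n;
\]
see \cite{AIM} or \cite[Section~4]{O2}. Then $\Pi\circ\psi_n^{-1}\in\mathcal M$, so $\operatorname{Re}c_n\le\eta$.

The Jacobian of $\psi_n$ is $k|\nabla v_n|^2$. Its integral over a large disk $D_L$ is $\pi L^2+o(1)$, while $\int_{D_L}\partial_tv_n=\pi L^2-\pi\operatorname{Re}c_n$. Hence
\[
\int_\C|\nabla(v_n-t)|^2+(n-1)\int_F|\nabla v_n|^2=2\pi\operatorname{Re}c_n\le2\pi\eta.
\]
Coordinates of homeomorphisms with locally bounded energy are locally equicontinuous, and $v_n-t=O(1/\zeta)$ uniformly. So a subsequence converges uniformly to a continuous function $v$ with
\[
\int_\C|\nabla(v-t)|^2\le2\pi\eta,\qquad\nabla v=0\text{ almost everywhere on }F.
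\]
In particular, $v$ is constant on the Jordan disk fibers. Each set $\{v=\tau\}\cup\{\infty\}$ is connected, being a nested intersection of continua of the form $\{|v_n-\tau|\le\delta\}\cup\{\infty\}$. Proposition~\ref{opening}(2), applied to $\Pi\circ\psi_n^{-1}$, shows that the oscillations of $v$ on the components of $\Pi^{-1}(S)$ add up to at most $\eta$. The same is true for $s$.

\emph{Step 2: two coordinates on $X$.} Flatten $s$ and $v$, with size at most $2\eta$, so that they become constant on each component of $\Pi^{-1}(S)$. Call the results $\xi_0$ and $\xi_2$. Then $\xi_2$ descends to a continuous function on $X\setminus\{\infty\}$. Near $J$, the function $\xi_0$ defines an almost test. Its oscillation is positive only on the countable set $Y\subset J$ of points whose fibers are Jordan disks.

Flatten $\xi_2$ and $\U$ again, by a very small amount, so that they are locally constant on an open set $O\supset Y$. We may take $O$ so close to $J$ that $h(O\cap\Omega)$ has area less than $\eta$. The changes made by Lemma~\ref{repair} take place in $O$, so the lemma applies to $\xi_0$ although $\xi_0$ is unbounded at $\infty$. It gives a function $\xi_1$, continuous on $X\setminus\{\infty\}$, with $\xi_1=\xi_0$ off $O$ and $\E(\xi_1-\xi_0)<\eta$.

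Any two of the functions $\xi_1$, $\xi_2$ and $u\in\U$ map $J$ to a set of zero area. For pairs from $\U$ this is our hypothesis. For $(\xi_2,u)$ it follows from Lemma~\ref{nullpair}(2). For $(\xi_1,\xi_2)$ and $(\xi_1,u)$ it follows on $J\setminus O$ from Lemma~\ref{nullpair}(1). On $O$, the second function in these pairs takes only countably many values.

\emph{Step 3: the peaks.} Put $\xi=(\xi_1,\xi_2)$. For $y\in J$ define
\[
u_y=\beta(\|\xi-\xi(y)\|).
\]
This is a test equal to $1$ near $y$. The points $\xi(y)$ lie in a disk depending only on $f$, and $\xi(z)-z$ is uniformly bounded for large $z$. So $u_y$ vanishes for $|z|\ge R$, since $R$ is large. At each point, $u_y$ agrees with one of two Lipschitz functions, one of $\xi_1$ alone and one of $\xi_2$ alone. Hence $\U$ together with any finite set of the $u_y$ is a null list.

In the coordinate $\zeta$ on $h(\Omega)$ we have
\[
|\nabla\xi_1|\le1+|\nabla(\xi_1-\xi_0)|,\qquad|\nabla\xi_2|\le1+|\nabla(v-t)|.
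\]
Therefore
\[
\E(u_y)\le2\int_{h(\Omega)}\beta'(\|\xi-\xi(y)\|)^2\,dA+2(1+2\pi)\|\beta'\|_\infty^2\,\eta.
\]
The function $v-t$ has mean zero on large circles. By the Poincar\'e inequality and the choice of $O$, the difference $\xi-\zeta$ is small in measure on bounded parts of $h(\Omega)$, with a bound that depends only on $\eta$ and tends to zero with it. Since $\beta'$ is uniformly continuous, the right side is less than $\varepsilon$ for all $y$ once $\eta$ is small. By compactness of $J$, finitely many of the $u_y$ suffice.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{poly}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Enumerate the pairs $(p,p')$ of distinct points of $\PP$. We build null lists in stages, starting from the empty list. Stage $n$ has three steps.
\begin{enumerate}
\item Let $(p,p')$ be the $n$-th pair. Flatten the current list so that it is constant near $p$. By Proposition~\ref{separate}, add a test with values in $[0,1]$ which is supported in that neighborhood, equals $1$ near $p$ and vanishes near $p'$. The list remains null.
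\item Apply Proposition~\ref{peaks} with $\varepsilon=1/n$.
\item Flatten the list so that it is locally constant near $\PP$. Use Proposition~\ref{opening} to choose a model $\Pi_n$ which retains it.
\end{enumerate}
We keep the total size of the flattenings applied to each test below $1/2$. So if $u$ was added at stage $k$, every $\Pi_n$ with $n\ge k$ retains a version of $u$ with energy at most $\E(u)$. This version vanishes where $u=0$ and is at least $1/2$ where $u=1$. Pass to a subsequence along which the conformal maps $h_n$ of the $\Pi_n$ converge to a conformal map $h$ on $\Omega$.

\emph{Continuity.} Let $x\in J$ and $k\ge1$. One of the peaks of stage $k$ equals $1$ on a connected neighborhood $N$ of $x$. By \eqref{diam}, we have $\diam h_n(N\cap\Omega)\le\omega(1/k)$ for $n\ge k$, where $\omega$ is taken to be increasing. The same bound holds for $h$. Hence $h$ extends to a continuous map $H:X\to\Ch$. Since $h$ is open and injective, $H(J)$ is disjoint from $h(\Omega)$.

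\emph{Injectivity on $\PP$.} Let $p\ne p'$ be points of $\PP$. The test $u$ added for this pair equals $1$ on a connected neighborhood $N$ of $p$ and vanishes on a connected neighborhood $N'$ of $p'$. The sets $\Pi_n^{-1}(N)$ and $\Pi_n^{-1}(N')$ are connected. Their diameters are bounded below, because $N$ and $N'$ contain open subsets of $\Omega$. If $H(p)=H(p')$, then the distance between these two sets tends to zero. Integrating over concentric circles that meet both sets shows that the retained versions of $u$ have energies tending to infinity. This is a contradiction.

\emph{Injectivity on $J$.} Suppose that $H(x)=H(y)$ for distinct $x,y\in J$. Let $p\in\PP$ be an interior point of the arc $[x,y]$. Two external rays landing at $p$, together with $p$ and $\infty$, form a Jordan curve $\Gamma\subset X$ which separates $x$ from $y$. The image $H(\Gamma)$ is a Jordan curve, and $h$ maps the two components of $\Omega\setminus\Gamma$ to its two sides. So the point $H(x)=H(y)$ lies on $H(\Gamma)$, and it must be $H(p)$. There are infinitely many choices of $p$, which contradicts injectivity on $\PP$.

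Thus $H$ is a homeomorphism of $X$ onto $\Ch$ which is conformal on $\Omega$. Its composition with the quotient map $\Ch\setminus\D\to X$ is a conformal welding of $\approx$. By Theorem~\ref{kiwi}, this covers every invariant dendritic lamination.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
After an affine conjugacy we may assume that $f$ is monic. The map $H\circ\pi$ proves (1).

For (2), note that $H\circ\pi$ is continuous and has finite energy on bounded parts of $\Omega$. If $J_f$ is Sobolev removable, then $H\circ\pi\in W^{1,2}_{\rm loc}(\C)$. Such a set is also conformally removable, so it has zero area \cite{JS}. By Weyl's lemma $H\circ\pi$ is holomorphic, and by its normalization it is the identity. Hence $\pi$ is injective, and $J_f$ is homeomorphic to the dendrite $J$.

For (3), apply Lemma~\ref{pullback} to the model $\Pi=H^{-1}$. The fibers of $\Pi'$ are points, so $\Pi'$ gives a second welding with the same normalization. By uniqueness, $\Pi'=\Pi$. Thus $H\circ g\circ H^{-1}=Q$ is a polynomial. Its basin of infinity is $H(\Omega)$, and its Julia set is the dendrite $H(J)$.
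\end{proof}

\end{document}
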